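\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\cok}{\mathrm{cok}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\sqf}{\mathrm{sf}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ep}{\epsilon}
\newcommand{\ra}{\rightarrow}

\numberwithin{equation}{section}

\begin{document}

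\title{The distribution of the kernel of a random integral matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $k \geq 2$, let $A_n$ be an $n \times (n+k)$ random matrix whose entries are independent copies of a bounded random integer that is not constant modulo any prime. The cokernel of $A_n$ is known to follow a Cohen--Lenstra distribution as $n \ra \infty$. The kernel of $A_n$ is typically a lattice of rank $k$ and covolume $n^{n/2}e^{O(n)}$. We prove that its shape converges in distribution to the Haar measure on the space of shapes, independently of the cokernel. More generally, we prove this for the lattice of relations among $k$ random elements of $\cok(P(X))$, where $X$ is a random integral square matrix and $P(t) \in \bZ[t]$ is monic and irreducible. It follows that the shortest nonzero integral solution of $n$ random linear equations in $n+k$ unknowns, with coefficients in $\{0,1\}$ or in $\{\pm 1\}$, has length $n^{n/2k}e^{O(n)}$. For the proof, we first show that a corner of the resolvent of $X$ gains entropy with each new row and column until its entropy is almost maximal. We then combine this with the Gowers uniformity of the shape of a lattice of relations.
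\end{abstract}

\maketitle

\section{Introduction}

We fix an integer $k \geq 2$. An integral $n \times (n+k)$ matrix $A_n$ of rank $n$ has a cokernel, which is a finite abelian group, and a kernel, which is a lattice of rank $k$ in $\bZ^{n+k}$. In this paper, we determine the limiting distribution of the kernel when $A_n$ is random. The cokernel is well understood. Following Friedman and Washington \cite{FW} and Wood \cite{Woo}, Nguyen and Wood \cite[Theorem 1.1]{NW} showed that
\begin{equation}\label{NW}
\lim_{n \ra \infty}\Prob(\cok(A_n) \simeq G) = \frac{1}{|G|^{k}|\Aut(G)|}\prod_{i=k+1}^{\infty}\zeta(i)^{-1}
\end{equation}
for every finite abelian group $G$. These limits sum to $1$, and they are valid for a wide class of entries, which includes the following.

\begin{defn} A random integer $\xi$ is \textbf{balanced} if it is bounded and there is no prime modulo which it is almost surely constant. A vector or a matrix is \textbf{$\xi$-random} if its entries are independent copies of $\xi$.
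\end{defn}

For example, a uniformly random element of $\{0,1\}$ is balanced. From now on, we fix a balanced $\xi$. We write $S$ for its support and $\ep$ for the smallest probability of an element of $S$, so that $\Prob(\xi \equiv a \bmod p) \leq 1-\ep$ for every integer $a$ and every prime $p$.

The right-hand side of \eqref{NW} is the Cohen--Lenstra measure for unit rank $k$. Venkatesh and Ellenberg \cite[Section 4.1]{VE} explain it by the map that sends an element of a number field, invertible outside a large set of $n$ primes, to its valuations at these primes. Modulo roots of unity, this map is an $n \times (n+k)$ matrix. Its cokernel is the class group and its kernel is the group of units. Thus \eqref{NW} describes one half of this model. The other half is trivial as an abstract group, and what there is to describe is its geometry.

\begin{notn} A \textbf{lattice} is a finitely generated free $\bZ$-module with a positive definite real quadratic form. The \textbf{shape} $[\Lambda]$ of a lattice $\Lambda$ is its class up to isometry and scaling. We write $\mc{L}_k = \SL_k(\bR)/\SL_k(\bZ)$ for the space of lattices in $\bR^k$ up to scaling and $\mc{S}_k = \mathrm{O}_k(\bR)\backslash \mc{L}_k$ for the space of shapes of rank $k$. We denote by $\mu_k$ both the Haar probability measure on $\mc{L}_k$ and its image on $\mc{S}_k$, and we regard functions on $\mc{S}_k$ as functions on $\mc{L}_k$. Subgroups of $\bZ^{n+k}$ carry the standard form unless we say otherwise.
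\end{notn}

Our main theorem also allows a polynomial, as in the work of Cheong and Yu \cite{CY} on $\cok(P(X))$.

\begin{thm}\label{main} Let $P(t) \in \bZ[t]$ be monic and irreducible. Let $X$ and $Y$ be independent $\xi$-random matrices of sizes $n \times n$ and $n \times k$, and put $A_n := (P(X) \mid Y)$. For any Borel set $\Omega \subset \mc{S}_k$ whose boundary has measure $0$, we have
\[\lim_{n \ra \infty}\Prob([\ker(A_n)] \in \Omega) = \mu_k(\Omega).\]
Moreover, for any set $\mc{C}$ of isomorphism classes of finite abelian groups, we have
\[\lim_{n \ra \infty}\Big(\Prob([\ker(A_n)] \in \Omega \text{ and } \cok(A_n) \in \mc{C}) - \mu_k(\Omega)\,\Prob(\cok(A_n) \in \mc{C})\Big) = 0.\]
\end{thm}

Taking $P(t) = t$ and using \eqref{NW}, we obtain the joint distribution of the kernel and the cokernel.

\begin{thm}\label{joint} Let $A_n$ be a $\xi$-random $n \times (n+k)$ matrix. For $\Omega$ as above and any finite abelian group $G$, we have
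\[\lim_{n \ra \infty}\Prob([\ker(A_n)] \in \Omega \text{ and } \cok(A_n) \simeq G) = \frac{\mu_k(\Omega)}{|G|^{k}|\Aut(G)|}\prod_{i=k+1}^{\infty}\zeta(i)^{-1}.\]
\end{thm}

Siegel's lemma, in the form given by Bombieri and Vaaler \cite{BV}, provides a nonzero integral solution of $A_nv = 0$ of length at most $n^{n/2k}e^{O(n)}$. The next corollary shows that a random system has no substantially shorter solution. It also covers random signs, which are not balanced.

\begin{cor}\label{siegel} Let $A_n$ be an $n \times (n+k)$ matrix that is either $\xi$-random or uniformly random with entries in $\{\pm 1\}$.
\begin{enumerate}
\item The distribution of $[\ker(A_n)]$ converges weakly to $\mu_k$.
\item With probability tending to $1$, all the successive minima of $\ker(A_n)$ are $n^{n/2k}e^{O(n)}$.
\item If $k = 2$ and $v$ is a shortest nonzero vector of $\ker(A_n)$, then for $0 \leq r \leq 1$ we have
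\[\lim_{n \ra \infty}\Prob\big(|v|^2 \leq r\,\covol(\ker(A_n))\big) = \frac{3r}{\pi}.\]
\end{enumerate}
\end{cor}

\begin{rmk} Our proof uses that the entries are identically distributed and that $P(t)$ is irreducible, neither of which is needed for the $p$-adic theorem in \cite{CY}. Our results concern the matrix model, and we make no claim about the units of actual number fields.
\end{rmk}

\subsection{Related works and the sources of our methods} When the dimension is fixed and the covolume grows, the shapes of primitive sublattices are known to equidistribute. See Schmidt \cite{Sch}, Aka, Einsiedler and Shapira \cite{AES}, and Horesh and Karasik \cite{HK}. For bounded entries and fixed $k$, the closest result that we know is due to Rudelson and Vershynin \cite[Theorem 4.3]{RV}. For centered entries, it implies that $\ker(A_n)$ is unlikely to contain a nonzero vector shorter than $e^{cn/k}$. Corollary \ref{siegel} replaces the exponent $cn/k$ with the correct one, $(n \log n)/2k + O(n)$.

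The theorems in \cite{Woo, CY} are proved by computing moments. Here the first moment would be a sum of $\Prob(A_nv = 0)$ over vectors $v$ of length about $n^{n/2k}$. The average term should have size $\exp(-cn^2\log n)$, whereas each nonzero term is at least $\ep^{n(n+k)}$. Hence almost all terms vanish, and the sum cannot be evaluated one term at a time.

We use entropy instead, and we borrow several ideas. The entropic triangle inequality is due to Ruzsa \cite{Ruz} (see also Tao \cite{Tao}), and handling a large multiplier through repeated doubling is an idea of Bukh \cite{Buk}. Conditioning on some coordinates in order to decorrelate the others is the pinning argument of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}. Lemma \ref{good} adapts arguments of Nguyen and Paquette \cite{NP} and of Nguyen and Wood \cite{NW}. Finally, the Haar measure enters through the equidistribution of Hecke points \cite{COU}.

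\subsection{Lattices of relations}\label{relations} For a finite abelian group $G$ and $u = (u_1,\dots,u_k) \in G^k$, we write $\langle u \rangle$ for the subgroup generated by $u_1, \dots, u_k$ and
\[\Lambda(u) := \{a \in \bZ^k : a_1u_1 + \cdots + a_ku_k = 0\}.\]
Suppose that $\det P(X) \neq 0$. Let $G = \cok(P(X))$, and let $u$ consist of the classes of the columns of $Y$. Then $\cok(A_n) = G/\langle u \rangle$, and
\begin{equation}\label{param}
\ker(A_n) = \{(-P(X)^{-1}Ya,\ a) : a \in \Lambda(u)\}.
\end{equation}
Thus Theorem \ref{main} describes the relations among $k$ random elements of $\cok(P(X))$. We prove the following quantitative version, in which other quadratic forms are allowed.

\begin{thm}\label{main2} Keep the notation of Theorem \ref{main}. Let $q_n$ be a quadratic form on $\bR^{n+k}$ such that $n^{-C}|v|^2 \leq q_n(v) \leq n^{C}|v|^2$ for a constant $C$. Let $\psi : \mc{S}_k \ra [-1,1]$ be the sum of a constant and a smooth compactly supported function, with $\int \psi\, d\mu_k = 0$. Put
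\[\Psi(X,Y) := \psi([\ker(A_n), q_n])\,\mathbf{1}(\cok(A_n) \in \mc{C})\]
if $\det P(X) \neq 0$, and $\Psi(X,Y) := 0$ otherwise. Then
\[\bE_X\big|\bE_Y \Psi(X,Y)\big| = O(n^{-1/30}).\]
\end{thm}

\subsection{Entropy} The logarithm of $|G|$ has order $n \log n$. In \S\ref{ruzsa} and \S\ref{growth}, we show that about $\sqrt{n}$ standard basis vectors have classes in $G$ that are jointly almost uniform, in the sense that each class falls short of the maximal entropy by only $n^{1/2+o(1)}$. Consequently, these classes avoid any event that is sufficiently rare for uniform elements of $G$. In \S\ref{sqfree}, we deduce that $G$ has a large cyclic factor. In \S\ref{fourier}, we use this factor to show that the shape of $\Lambda(u)$ has a very small Gowers $U^3$-norm as a function of $u$. In \S\ref{last}, we modify $3k$ entries of $Y$ in about $n^{1.2}$ ways, using only about $n^{0.4}$ basis vectors. A bias among the resulting shapes is then a sufficiently rare event.

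\begin{notn} We assume throughout that $n$ is large. Implied constants may depend on $\xi$, $P$, $k$, $\psi$, and $C$. We write $\tO(x)$ for $O(x(\log n)^{O(1)})$. We use $H(\cdot \mid \cdot)$ for conditional Shannon entropy with natural logarithms, and $\varphi$ for Euler's function. We put
\[d := \deg(P), \qquad \ell_0 := \lceil \log^2 n \rceil, \qquad \ell := 2\ell_0^2, \qquad \rho := \lfloor \sqrt{n} \rfloor.\]
\end{notn}

\section{Reductions to Theorem \ref{main2}}

In this section, we use Lemma \ref{good}, whose proof is independent of it. In particular, $\det P(X) \neq 0$ with probability tending to $1$.

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{main2}] We can find functions $\psi_- \leq \mathbf{1}_{\Omega} \leq \psi_+$, each the sum of a constant and a smooth compactly supported function, such that $\int(\psi_+ - \psi_-)\,d\mu_k$ is as small as we like. Applying Theorem \ref{main2} to multiples of $\psi_{\pm} - \int \psi_{\pm}\,d\mu_k$ gives the second assertion. The first is the case where $\mc{C}$ contains every finite abelian group.
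\end{proof}

\begin{proof}[Proof of Corollary \ref{siegel} assuming Theorem \ref{main2}] First, let $A_n = (X \mid Y)$ be $\xi$-random. Then (1) is part of Theorem \ref{main}. We have
\[\covol(\ker(A_n)) = \det(A_nA_n^T)^{1/2}/|\cok(A_n)|.\]
The denominator is bounded in probability by \eqref{NW}. The numerator is at least $|\det X|$, and it is at most $n^{n/2}e^{O(n)}$ by Hadamard's inequality. By Lemma \ref{good}, the covolume is therefore $n^{n/2}e^{O(n)}$ with probability tending to $1$. Since the shapes are tight by (1), we get (2).

Now let $A_n$ have random signs. Multiplying rows and columns by signs, we may assume that the first row and the first column consist of $1$'s, while the other entries are independent and uniform. Subtracting the first row from the others identifies $\ker(A_n)$ with the kernel of a uniformly random $(n-1) \times (n-1+k)$ matrix with entries in $\{0,1\}$, equipped with the form $|v|^2 + (\sum_i v_i)^2$. Theorem \ref{main2} applies to this form, and lengths change by a factor $O(\sqrt{n})$. This gives (1) and (2).

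For (3), if $\tau$ represents the shape in the usual fundamental domain of the upper half-plane, then $|v|^2/\covol(\ker(A_n)) = 1/\mathrm{Im}(\tau)$. The region $\mathrm{Im}(\tau) \geq 1/r$ has measure $3r/\pi$.
\end{proof}

\section{Good matrices}

\subsection{Generators of the cokernel} Let $R := \bZ[t]/(P(t))$, let $\theta \in R$ be the image of $t$, and let $K$ be the fraction field of $R$. The \textbf{size} of an element of $K$ is the largest absolute value of its complex conjugates.

For $n/2 \leq m \leq n$, let $X_m$ be the upper left $m \times m$ corner of $X$. We put
\[M = M_m := X_m - \theta I_m, \qquad G := R^m/MR^m, \qquad G' := R^m/M^TR^m.\]
As observed by Lee \cite{Lee} and used in \cite[\S 1.1]{CY}, the inclusion $\bZ^m \subset R^m$ induces an isomorphism $\cok(P(X_m)) \simeq G$. If $\det M \neq 0$, then $|G| = |G'| = |\Nm(\det M)| = |\det P(X_m)|$. We write $e_1, \dots, e_m$ for the standard basis.

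\begin{defn} Let $C_0$ be a large constant. We say that $X_m$ is \textbf{good} if
\begin{enumerate}
\item[(a)] $M$ is invertible over $K$ and the entries of $M^{-1}$ have size at most $n^{C_0}$, and
\item[(b)] $e_1, \dots, e_{\ell}$ generate both $G$ and $G'$ as $R$-modules.
\end{enumerate}
\end{defn}

\begin{lem}\label{good} The matrix $X_m$ is good with probability $1 - O(n^{-10})$. With probability $1 - \tO(n^{-1/2})$, we have $\log|\det P(X_m)| = \frac{d}{2}m\log m + O(n)$.
\end{lem}

\begin{proof} Tao and Vu \cite[Theorem 2.1]{TV08} showed that for any fixed complex number $\theta'$, we have $\|(X_m - \theta' I_m)^{-1}\| \leq n^{O(1)}$ with probability $1 - O(n^{-10})$. Applying this to the roots of $P$ gives (a).

For (b), by symmetry it is enough to treat $G$. Delete the first $\ell$ rows of $M$. We must show that the $m$ columns of the remaining matrix span $(R/\mf{m})^{m-\ell}$ for every maximal ideal $\mf{m}$. Let $F$ be $K$ or some $R/\mf{m}$, and let $c_j(F)$ be the codimension of the span of the first $j$ columns over $F$. A column lies in a given subspace of codimension $c$ with probability at most $(1-\ep)^c$, because $c$ of its entries are then determined by the others.

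Call $\mf{m}$ \emph{suspect} at time $j$ if $c_j(R/\mf{m}) > c_j(K)$. Every such $\mf{m}$ contains a nonzero minor of maximal order of the first $j$ columns, and we may use the same minor for all of them. Its norm is at most $e^{O(n\log n)}$, so there are at most $n^2$ suspects at each time. Hence, outside an event of probability $O(n^3(1-\ep)^{\ell_0})$, the following hold for every $j$, both for $F = K$ and for the residue field $F$ of any suspect at time $j$:
\begin{enumerate}
\item[(i)] if $c_j(F) \geq \ell_0$ and $j < m$, then $c_{j+1}(F) = c_j(F) - 1$;
\item[(ii)] if $c_j(F) > 0$ and $j + \ell_0 \leq m$, then $c_{j+\ell_0}(F) < c_j(F)$.
\end{enumerate}
By (i) and induction, for $j \leq j_0 := m - \ell - \ell_0$ we have $c_j(K) = m - \ell - j$ and $c_j(R/\mf{m}) \leq c_j(K) + 1$ for every $\mf{m}$. By (ii), we have $c_j(K) = 0$ from time $j_0 + \ell_0^2$ on. After that time, every $\mf{m}$ with $c_j(R/\mf{m}) > 0$ is suspect. By (ii) again, all codimensions vanish at time $j_0 + \ell_0^2 + \ell_0(\ell_0+1) = m$.

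For the last assertion, the upper bound is Hadamard's inequality. For a root $\theta'$, write $|\det(X_m - \theta' I_m)| = \prod_j \delta_j$, where $\delta_j$ is the distance from the $(m-j+1)$-th column to the span of the previous ones. Given the previous columns, $\delta_j^2$ is the squared norm of an orthogonal projection, of rank at least $j$, of a vector with independent bounded entries. Expanding it shows that $\bE\delta_j^2 \geq j\,\mathrm{Var}(\xi)$ and $\mathrm{Var}(\delta_j^2) = O(\bE\delta_j^2)$. Hence $\delta_j^2 < j\,\mathrm{Var}(\xi)/2$ has probability $O(1/j)$. With probability $1 - \tO(n^{-1/2})$, this happens for at most $\sqrt{n}$ values of $j$. For those values, (a) gives $\delta_j \geq n^{-O(1)}$, and the lower bound follows.
\end{proof}

\subsection{Windows} To compare the groups $G$ that come from different matrices, we embed them in one group. If $M$ is singular, we interpret $M^{-1}$ as $0$.

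\begin{defn} For $x, y \in R^m$, put $\langle x, y \rangle := x^TM^{-1}y \in K$. The \textbf{window} $\Theta_s$ is the upper left $s \times s$ corner of $M^{-1}$. We define $R$-linear maps $\cl, \cl' : R^m \ra (K/R)^{\ell}$ by
\[\cl(y) := (\langle e_j, y \rangle \bmod R)_{j \leq \ell} \qquad \text{and} \qquad \cl'(x) := (\langle x, e_i \rangle \bmod R)_{i \leq \ell}.\]
\end{defn}

For $s \geq \ell$, the window $\Theta_s$ determines $\cl(e_i)$ and $\cl'(e_i)$ for all $i \leq s$.

\begin{lem}\label{coord} Suppose that $X_m$ is good. Then $\cl$ and $\cl'$ identify $G$ and $G'$ with subgroups of $(K/R)^{\ell}$ that are determined by $\Theta_{\ell}$. Moreover, $\langle x,y \rangle \bmod R$ is determined by $\Theta_{\ell}$, $\cl(y)$, and $\cl'(x)$.
\end{lem}

\begin{proof} Modulo $R$, the pairing factors through $G' \times G$. If $\cl(y) = 0$, then (b) gives $\langle x, y \rangle \in R$ for every $x$, so $y \in MR^m$. Thus $\cl$ embeds $G$, and by (b) its image is the $R$-span of $\cl(e_1), \dots, \cl(e_{\ell})$. The same applies to $\cl'$. Finally, if $\cl(y) = \sum_{i \leq \ell} a_i\cl(e_i)$ with $a_i \in R$, then $\langle x,y \rangle \equiv \sum_{i \leq \ell} a_i \langle x, e_i \rangle \bmod R$.
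\end{proof}

We make these identifications from now on. The next lemma bounds entropies from above. It also shows that a variable of almost maximal entropy avoids rare events.

\begin{lem}\label{transfer} Let $W$ and $Z$ be functions of $O(n^2)$ copies of $\xi$. Suppose that on an event $\mc{A}$ of probability $1 - O(n^{-10})$, the variable $W$ lies in a finite set $\mc{W}(Z)$. Let $\mc{E}(Z) \subset \mc{W}(Z)$ be possibly empty subsets of density at most $e^{-L}$. Then
\[H(W \mid Z) \leq 2 + \bE\big(\mathbf{1}_{\mc{A}}\log|\mc{W}(Z)|\big) - L\,\Prob(\mc{A} \text{ and } W \in \mc{E}(Z)).\]
\end{lem}

\begin{proof} There are three cases: $\mc{A}$ fails, $\mc{A}$ holds with $W \in \mc{E}(Z)$, or $\mc{A}$ holds with $W \notin \mc{E}(Z)$. Revealing the case costs at most $\log 3$. In each case, we bound the entropy by the logarithm of the number of possible values. The first case contributes $O(n^{-8})$.
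\end{proof}

We put
\[B_m := 2 + \bE\big(\mathbf{1}(X_m \text{ is good})\log|G|\big) = O(n\log n),\]
so that $H(\cl(y) \mid \Theta_{\ell}) \leq B_m$ for every vector $y$, random or not, that we consider.

\subsection{Adding a row and a column} Write
\[M_{m+1} = \begin{bmatrix} M & y \\ x^T & x_0 - \theta \end{bmatrix} \qquad \text{and} \qquad \sigma := x_0 - \theta - \langle x, y \rangle,\]
where $x$ and $y$ are $\xi$-random and independent of each other and of $X_m$. If $M$ and $M_{m+1}$ are invertible, then $\det M_{m+1} = \sigma \det M$ and
\begin{equation}\label{schur}
M_{m+1}^{-1} = \begin{bmatrix} M^{-1} + \sigma^{-1}M^{-1}yx^TM^{-1} & -\sigma^{-1}M^{-1}y \\ -\sigma^{-1}x^TM^{-1} & \sigma^{-1} \end{bmatrix}.
\end{equation}
If both $X_m$ and $X_{m+1}$ are good, then $\sigma$ and $\sigma^{-1}$ have size $n^{O(1)}$. Hence
\begin{equation}\label{slow}
|B_{m+1} - B_m| = O(\log n).
\end{equation}

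\section{Application of Ruzsa's triangle inequality}\label{ruzsa}

\subsection{Strategy} In this section, we fix $m$. Let $x, y \in \bZ^m$ be $\xi$-random and independent of each other and of $X_m$. For $\ell \leq s \leq 4\rho$, we put
\[h_m(s) := H(\cl(e_{s+1}) \mid \Theta_s) \qquad \text{and} \qquad h_m^+(s) := H(\cl(y) \mid \Theta_s, \cl'(x)).\]
Conjugating $X_m$ by a permutation that fixes $1, \dots, s$ preserves its distribution, leaves $\Theta_s$ unchanged, and permutes the $\cl(e_i)$ with $i > s$. If we also permute the coordinates of $x$ and $y$, then $\cl'(x)$ and $\cl(y)$ are unchanged. We refer to this as \emph{symmetry}. It shows that $h_m(s) = H(\cl(e_i) \mid \Theta_s)$ for every $i > s$, so $h_m$ is non-increasing. We also have $0 \leq h_m(s) \leq B_m$.

We show that the class of a random vector has more entropy than the class of a basis vector, unless the latter already has almost maximal entropy. The idea is as follows. If the two entropies were close, then adding and doubling such classes would hardly increase entropy. However, a few additions and doublings of random vectors produce an almost uniform element of $G$.

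\begin{lem}[Ruzsa]\label{triangle} For finitely supported random elements $W, W', V$ of an abelian group, we have
\[H(W + W') \leq H(W + V) + H(W' - V) - H(V \mid W, W').\]
The same holds if all entropies are conditioned on a further variable.
\end{lem}

\begin{proof} We have $H(W+V) + H(W'-V) \geq H(W+V, W+W') \geq H(W+W') + H(W+V \mid W, W')$.
\end{proof}

\subsection{The gain of entropy}

\begin{lem}\label{gain} There are a number $\gamma \in (0,1]$ independent of $m$, with $1/\gamma = O(\log^3 n)$, and numbers $\lambda_m(s) \geq 0$ with $\sum_{s=\ell}^{3\rho}\lambda_m(s) = \tO(n)$, such that for $\ell \leq s \leq 3\rho$ we have
\[h_m^+(s) \geq h_m(s) + \gamma(B_m - h_m(s)) - \lambda_m(s).\]
\end{lem}

\begin{proof} Let $J := \lceil (d+4)\log_2 n \rceil$ and $r := (J+1)\ell_0$. Let $y_1 = y, y_2, \dots, y_r$ be independent copies of $y$, independent of $X_m$ and $x$. Put $U_j := \cl(y_j)$ and $\mathbf{U} := (U_1, \dots, U_r, \cl'(x))$. Given $s$, put $v_i := \cl(e_{s+i})$ and $v := (v_1, v_2, v_3, v_4)$, and define
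\[\kappa(s) := 4h_m(s) - H(v \mid \Theta_s, \mathbf{U}) + \ell \geq \ell.\]
Since $\Theta_{s+i}$ determines $v_1, \dots, v_i$, the chain rule gives
\[\kappa(s) \leq 4\big(h_m(s) - h_m(s+4)\big) + \big(H(\mathbf{U} \mid \Theta_s) - H(\mathbf{U} \mid \Theta_{s+4})\big) + \ell.\]
The sum over $s$ telescopes, and $H(\mathbf{U} \mid \Theta_{\ell}) \leq (r+1)B_m$. Hence $\sum_s \kappa(s) = \tO(n)$.

Now fix $s$. We abbreviate $h_m(s)$, $h_m^+(s)$, $\kappa(s)$ to $h$, $h^+$, $\kappa$, and we write $H_*$ for entropy conditioned on $(\Theta_s, \cl'(x))$. Then $H_*(v_i) \leq h$ and $H_*(v \mid U_1, \dots, U_r) \geq 4h - \kappa$. Therefore
\begin{equation}\label{probe}
H_*\big(v_i \mid U_1, \dots, U_r, (v_j)_{j \neq i}\big) \geq h - \kappa.
\end{equation}
Multiplication by a nonzero integer $c$ on $(K/R)^{\ell}$ has kernel of order $|c|^{d\ell}$. For bounded $c$, it thus lowers any entropy by at most $O(\ell) = O(\kappa)$. We use this without further mention.

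\smallskip
\emph{Step 1: fixing four coordinates.} For $w \in S^4$, let $U^w$ be the class of the vector obtained from $y$ by replacing its coordinates $s+1, \dots, s+4$ with $w$. Let $\omega \in S^4$ consist of the actual coordinates. Then $U_1 = U^{\omega}$, and $\omega$ is independent of $(X_m, x, (U^w)_w)$. Hence
\[\sum_w \Prob(\omega = w)H_*(v \mid U^w) = H_*(v \mid U_1, \omega) \geq 4h - O(\kappa).\]
Each entropy on the left is at most $4h$ and each weight is at least $\ep^4$, so
\begin{equation}\label{probew}
H_*(v \mid U^w) \geq 4h - O(\kappa) \quad \text{for every } w.
\end{equation}
Given $w$, choose $w' \in S^4$ that differs from $w$ exactly in the first coordinate. Then $U^w = U^{w'} + cv_1$ for a bounded $c \neq 0$, and \eqref{probew} gives $H_*(U^w) \geq H_*(cv_1 \mid U^{w'}) \geq h - O(\kappa)$. On the other hand,
\[h^+ = H_*(U_1) \geq \sum_w \Prob(\omega = w)H_*(U^w).\]
It follows that there is a constant $C_1$ such that $\delta := h^+ - h + C_1\kappa$ satisfies $\delta \geq \kappa$, and that
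\begin{equation}\label{Uw}
H_*(U^w) \leq h + O(\delta) \quad \text{for every } w.
\end{equation}

\emph{Step 2: combinations of basis vectors.} Let $\xi_0 \neq \xi_1$ be elements of $S$, and let $a_1, \dots, a_4 \in \{0, \pm 1\}$. Then $(\xi_1 - \xi_0)\sum_i a_iv_i = U^w - U^{w'}$ for some $w$ and $w'$. By \eqref{probew}, conditioning on $U^{w'}$ lowers the entropy of any function of $v$ by at most $O(\kappa)$. Thus \eqref{Uw} gives
\[H_*\Big(\sum_i a_iv_i\Big) \leq H_*(U^w - U^{w'} \mid U^{w'}) + O(\kappa) \leq h + O(\delta).\]
Let $W$ be an integral combination of $v_2$ and $v_3$, and let $i \in \{2,3\}$. By Lemma \ref{triangle} with $V = v_4$, followed by \eqref{probe} and symmetry, we have
\[H_*(W \pm v_i + v_1) \leq H_*(W + v_4) + H_*(\pm v_i + v_1 - v_4) - (h - \kappa) \leq H_*(W + v_1) + O(\delta).\]
By induction, for all bounded integers $a_2$ and $a_3$ we have
\begin{equation}\label{comb}
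H_*(v_1 + a_2v_2 + a_3v_3) \leq h + O(\delta).
\end{equation}

\emph{Step 3: one random vector.} Let $\tau \in \{1,2\}$. Given $w$, choose $w'$ that differs from $w$ exactly in the third coordinate, so that $U^{w'} = U^w + cv_3$ for a bounded $c \neq 0$. By Lemma \ref{triangle} with $V = cv_3$, we have
\[H_*(U^w + v_1 - \tau v_2) \leq H_*(U^{w'}) + H_*(v_1 - \tau v_2 - cv_3) - H_*(cv_3 \mid U^w, v_1, v_2).\]
This is at most $h + O(\delta)$ by \eqref{probew}, \eqref{Uw}, and \eqref{comb}. We average over $w$ and use $H(\omega) = O(1)$. Since the $y_j$ are interchangeable, we obtain
\begin{equation}\label{one}
H_*(U_j + v_1 - \tau v_2) \leq h + O(\delta) \quad \text{for } 1 \leq j \leq r.
\end{equation}

\emph{Step 4: adding and doubling.} Put $z_0 := 0$ and $z_j := \tau_jz_{j-1} + y_j$, where $\tau_j := 2$ if $j \equiv 1 \bmod \ell_0$ and $\tau_j := 1$ otherwise. We apply Lemma \ref{triangle} with $W = \tau_j\cl(z_{j-1})$, $W' = U_j + v_1$, and $V = \tau_jv_2$. By \eqref{probe}, \eqref{one}, and symmetry, we have
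\[H_*(\cl(z_j) + v_1) \leq H_*\big(\tau_j(\cl(z_{j-1}) + v_2)\big) + O(\delta) \leq H_*(\cl(z_{j-1}) + v_1) + O(\delta).\]
Since $X_m$ and $x$ determine $\Theta_s$, $\cl'(x)$, and $v_1$, it follows that
\begin{equation}\label{horner}
H(\cl(z_r) \mid X_m) \leq H_*(\cl(z_r) + v_1) \leq h + O(r\delta).
\end{equation}

\emph{Step 5: the class of $z_r$ is almost uniform.} The coordinates of $z_r$ are independent, and each has the form $\sum_{i=0}^{J}2^i\Sigma_i$, where the $\Sigma_i$ are independent sums of $\ell_0$ copies of $\xi$. Let $p$ be its probability mass function, which is supported on an interval of length $O(\ell_02^J)$. Write $\|\alpha\|$ for the distance from $\alpha$ to $\bZ$. Since $\xi$ is balanced, we have $|\bE e^{2\pi i \alpha \xi}| \leq e^{-c\|\alpha\|^2}$ for some $c > 0$. If $\|\alpha\| \geq 2^{-J-2}$, then $\|2^i\alpha\| \geq 1/4$ for some $0 \leq i \leq J$, so $|\hat{p}(\alpha)| \leq e^{-c\ell_0/16}$. Hence
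\[\sum_{j \in \bZ}|p(j+1) - p(j)|^2 = \int_0^1|e^{2\pi i\alpha} - 1|^2|\hat{p}(\alpha)|^2\,d\alpha = O(2^{-3J}),\]
and the Cauchy--Schwarz inequality gives $\sum_j|p(j+1) - p(j)| = O(\ell_0^{1/2}2^{-J})$.

Fix a good $X_m$. Every element of $\cok(P(X_m))$ has a representative in $P(X_m)[0,1)^m$, and the absolute values of its coordinates sum to $O(n^{d+1})$. Translation by such a vector changes the distribution of $z_r$ by $O(n^{-2})$ in total variation. Averaging over the representatives, we see that $\cl(z_r)$ is within $O(n^{-2})$ of uniform on $G$. Its entropy is therefore at least $\log|G| - 1$.

Thus the left-hand side of \eqref{horner} is at least $B_m - 3$. As $\delta \geq 1$, we get $B_m - h = O(r\delta)$. This is the assertion, with $\gamma$ a small constant multiple of $1/r$ and $\lambda_m(s) := C_1\kappa(s)$.
\end{proof}

\section{Entropy of windows}\label{growth}

By \eqref{schur}, a random vector for $X_m$ becomes a basis vector for $X_{m+1}$. Hence the gain in Lemma \ref{gain} accumulates as $m$ grows.

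\begin{thm}\label{entropy} Let $m \in \{n-1, n\}$. Then $h_m(s) \geq B_m - \tO(\sqrt{n})$ for $\ell \leq s \leq \rho$. Moreover, for $x$ and $y$ as in \S\ref{ruzsa}, we have
\[H(\cl(y), \cl'(x) \mid \Theta_{\ell}) \geq 2B_m - \tO(\sqrt{n}).\]
\end{thm}

\begin{proof} For now, let $m$ be arbitrary and let $\ell \leq s \leq 3\rho$. Put
\[F_m(s) := H(\Theta_s) \qquad \text{and} \qquad h_m^{(2)}(s) := H(\cl(e_{s+1}), \cl'(e_{s+1}) \mid \Theta_s).\]
By symmetry, $h_m^{(2)}$ is non-increasing. Since $X_m^T$ has the same distribution as $X_m$, we have
\begin{equation}\label{pair}
h_m^{(2)}(s) \leq 2h_m(s) \qquad \text{and} \qquad H(\cl(y), \cl'(x) \mid \Theta_s) \geq 2h_m^+(s).
\end{equation}
Suppose that $X_m$ is good and that we know $\Theta_s$, $\cl(e_{s+1})$, and $\cl'(e_{s+1})$. By Lemma \ref{coord}, we then know the $2s+1$ new entries of $\Theta_{s+1}$ modulo $R$. They have size at most $n^{C_0}$, so each has $n^{O(1)}$ possible values. Lemma \ref{transfer} gives the second of the inequalities
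\begin{equation}\label{incr}
h_m^{(2)}(s) \leq F_m(s+1) - F_m(s) \leq h_m^{(2)}(s) + O(s\log n),
\end{equation}
and the first is clear. We also have $F_m(\ell) = \tO(n)$, because each entry of $M^{-1}$ is a ratio of determinants and has $e^{O(n\log n)}$ possible values.

Consider the submatrix of $M_{m+1}^{-1}$ with rows and columns in $\{1, \dots, s, m+1\}$. By symmetry, its entropy is $F_{m+1}(s+1)$. By \eqref{schur}, it determines $\Theta_s$, $\cl(y)$, and $\cl'(x)$ whenever $M_m$ and $M_{m+1}$ are invertible. Thus
\[F_{m+1}(s+1) \geq F_m(s) + 2h_m^+(s) - 2.\]
Lemma \ref{gain} and \eqref{pair} give $2h_m^+(s) \geq (1-\gamma)h_m^{(2)}(s) + 2\gamma B_m - 2\lambda_m(s)$. Together with \eqref{incr}, this yields
\begin{equation}\label{step}
F_{m+1}(s+1) \geq F_m(s+1) + \gamma\big(2B_m - h_m^{(2)}(s)\big) - 2\lambda_m(s) - \tO(\sqrt{n}).
\end{equation}
Summing the first inequality of \eqref{incr}, we also have
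\begin{equation}\label{concave}
F_m(s+1) \geq (s+1-\ell)h_m^{(2)}(s) \geq (s+1)h_m^{(2)}(s) - \tO(n).
\end{equation}

Now let $m_1 \in \{n-1,n\}$ and $T := \lceil 9\rho\gamma^{-1}\log n \rceil = \tO(\sqrt{n})$. For $m_1 - T \leq m \leq m_1$, we have $B_m = B_{m_1} + \tO(\sqrt{n})$ by \eqref{slow}. By Lemma \ref{gain}, we may choose $s$ with $2\rho \leq s < 3\rho$ such that
\[\sum_{m = m_1 - T}^{m_1 - 1}\lambda_m(s) \leq \frac{T}{\rho}\,\tO(n) = \tO(n).\]
Put $\Delta_m := 2(s+1)B_{m_1} - F_m(s+1)$. Then \eqref{step} and \eqref{concave} give
\[\Delta_{m+1} \leq \Big(1 - \frac{\gamma}{s+1}\Big)\Delta_m + 2\lambda_m(s) + \tO(\sqrt{n}).\]
We have $\Delta_{m_1 - T} \leq n^2$ and $(1 - \gamma/(s+1))^T \leq n^{-3}$. Iterating $T$ times, we obtain $\Delta_{m_1} \leq \tO(n)$.

On the other hand, \eqref{pair} and \eqref{incr} give $F_{m_1}(s+1) \leq \tO(n) + 2\sum_{i=\ell}^{s}h_{m_1}(i)$. Hence
\[\sum_{i=\ell}^{s}\big(B_{m_1} - h_{m_1}(i)\big) = \tO(n).\]
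The terms are non-negative and non-decreasing, and $s \geq 2\rho$. So every term with $i \leq \rho$ is $\tO(\sqrt{n})$, which is the first assertion.

For the second, choose $i$ with $\ell \leq i \leq \rho$ and $\lambda_{m_1}(i) = \tO(\sqrt{n})$. Lemma \ref{gain} gives $h_{m_1}^+(i) \geq B_{m_1} - \tO(\sqrt{n})$. We conclude by \eqref{pair}, since $\Theta_i$ determines $\Theta_{\ell}$.
\end{proof}

\section{Size of the square-free part of $\det P(X)$}\label{sqfree}

The shapes of the lattices $\Lambda(u)$ do not equidistribute for every large group. For example, if $G = (\bZ/p\bZ)^k$ with $p$ large, then $\Lambda(u)$ is usually $p\bZ^k$. In this section, we exclude such groups. For a nonzero integer $D$, let $\sqf(D)$ be the product of the primes that divide $D$ exactly once.

\begin{lem}\label{sf} With probability $1 - O(n^{-0.4})$, we have $\sqf(\det P(X)) \geq \exp(n^{0.99})$.
\end{lem}

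\begin{proof} Take $m = n-1$ and $D := |G|$. In the notation of \eqref{schur}, we have $|\det P(X)| = D|\Nm(\sigma)|$. By Lemma \ref{good}, we may restrict attention to the event that $X_m$ and $X$ are good and $D \geq e^n$.

Let $\mc{O}$ be the ring of integers of $K$, let $\mf{b} := \{\beta \in \mc{O} : \beta M^{-1} \text{ has entries in } \mc{O}\}$, and let $b := \Nm(\mf{b})$. Every entry of $M^{-1}$ is an $R$-linear combination of $1$ and the entries of $\Theta_{\ell}$. Thus $\Theta_{\ell}$ determines $\mf{b}$, as well as $D$. The $\mc{O}$-modules $\widetilde{G} := \mc{O}^m/M\mc{O}^m$ and $\widetilde{G}' := \mc{O}^m/M^T\mc{O}^m$ have order $D$ and annihilator $\mf{b}$, and they are generated by $e_1, \dots, e_{\ell}$. Hence $b$ divides $D$, and $\log b \geq n/\ell$.

We first bound the probability that the pairing of a uniform element of $G' \times G$ takes a given value in $K/R$. The pairing is additive in each variable, so this probability is largest for the value $0$. The images of $G$ and $G'$ in $\widetilde{G}$ and $\widetilde{G}'$ have index at most $[\mc{O}:R]^{\ell} = b^{o(1)}$. A uniform element of $\widetilde{G}'$ has a given annihilator $\mf{d} \mid \mf{b}$ with probability at most $\Nm(\mf{d})/b$. Such an element pairs to $0 \in K/\mc{O}$ with a uniform element of $\widetilde{G}$ with probability $1/\Nm(\mf{d})$. Since $\mf{b}$ has $b^{o(1)}$ divisors, each value has probability at most $b^{-1+o(1)}$.

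The element $\sigma$ is nonzero, lies in $\mf{b}^{-1}$, and has size at most $n^{C_0+3}$. Call an element $\alpha$ with these three properties \emph{bad} if $\sqf(D\,\Nm(\alpha)) < b^{1/4}$. For a bad $\alpha$, consider the positive integer $c := \Nm(\alpha\mf{b}) \leq b^{1+o(1)}$, and note that $D|\Nm(\alpha)| = (D/b)c$. Write $c = c_1c_2c_3$, where $c_1$ is the part of $c$ composed of primes dividing $D$, and $c_3 := \sqf(c/c_1)$. Then $c_2$ is square-full and $c_3 < b^{1/4}$. The sum of $c_2^{-2/3}$ over square-full integers converges, and
\[\prod_{p \mid D}(1 - p^{-2/3})^{-1} \leq \exp(\tO(n^{1/3})) = b^{o(1)}.\]
Hence there are at most $b^{2/3+o(1)}$ possibilities for $c_1c_2$, and at most $b^{11/12+o(1)}$ for $c$. Each $c$ is the norm of at most $b^{o(1)}$ ideals. The logarithms of the absolute values of the conjugates of $\alpha$ are $O(\log b)$, so by Dirichlet's unit theorem each ideal $\alpha\mf{b}$ comes from at most $(\log b)^{O(1)}$ elements $\alpha$. Thus there are at most $b^{11/12+o(1)}$ bad elements.

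Let $\mc{E}(\Theta_{\ell}) \subset G' \times G$ consist of the pairs whose pairing is congruent modulo $R$ to the negative of a bad element. (We let it be empty if $D < e^n$.) Its density is at most $b^{-1/13} \leq \exp(-n^{0.99})$. By Lemma \ref{transfer} and Theorem \ref{entropy}, the probability that $X_m$ is good and $(\cl'(x), \cl(y)) \in \mc{E}(\Theta_{\ell})$ is $\tO(n^{-0.49})$. Since $\sigma \equiv -\langle x,y \rangle \bmod R$, outside this event $\sigma$ is not bad, and then $\sqf(\det P(X)) \geq b^{1/4} \geq \exp(n^{0.99})$.
\end{proof}

\section{Fourier analysis of the shape of a lattice of relations}\label{fourier}

\subsection{Preliminaries} There are no random matrices in this section.

\begin{defn} A finite abelian group $G$ is \textbf{admissible} if it is generated by $d\ell$ elements, $\log|G| \leq n^2$, and $\sqf(|G|) \geq \exp(n^{0.99})$. Given a constant $C_2$, a matrix $g \in \GL_k(\bR)$ is \textbf{moderate} if $\|g\|, \|g^{-1}\| \leq n^{C_2}$.
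\end{defn}

We fix an admissible $G$. With $\psi$ and $\mc{C}$ as in Theorem \ref{main2}, we define $f_g : G^k \ra [-1,1]$ by
\[f_g(u) := \psi(g\Lambda(u))\,\mathbf{1}(G/\langle u \rangle \in \mc{C}).\]
This function is invariant under scaling:
\begin{equation}\label{scale}
f_g(au) = f_g(u) \quad \text{for every integer } a \text{ prime to } |G|.
\end{equation}
For a character $\eta$ of $G^k$, we write $\hat{f}(\eta) := \bE_uf(u)\eta(u)$. For real $f$, we put $\partial_vf(u) := f(u)f(u+v)$. The Gowers $U^3$-norm \cite[Chapter 11]{TV06} is given by
\[\|f\|_{U^3}^8 = \bE_v\sum_{\eta}|\widehat{\partial_vf}(\eta)|^4.\]

Let $T_j$ be the operator that averages a function on $\mc{L}_k$ over the sublattices of index $j$. For a prime $p$, the norm of $T_p$ on the functions of mean zero in $L^2(\mc{L}_k)$ is $O(p^{-1/4})$. This is a weak form of the bounds of Clozel, Oh and Ullmo \cite[\S 1]{COU}. For square-free $j$, we have $T_j = \prod_{p \mid j}T_p$, so
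\begin{equation}\label{hecke}
\|T_j\psi\|_2 = O(j^{-1/5}).
\end{equation}

\subsection{Bounds for Fourier coefficients}

\begin{lem}\label{linear} If $g$ is moderate, then $|\hat{f}_g(\eta)| \leq \exp(-n^{0.97})$ for every character $\eta$.
\end{lem}

\begin{proof} Let $q$ be the order of $\eta$. By \eqref{scale}, there are $\varphi(q)$ characters with the same coefficient, so Parseval's identity gives $|\hat{f}_g(\eta)| \leq \varphi(q)^{-1/2}$. This is enough if $q > \exp(n^{0.98})$.

Otherwise, let $N$ be the largest divisor of $\sqf(|G|)$ prime to $q$, so that $N \geq \exp(n^{0.99}/2)$. Write $G = G_0 \times \bZ/N\bZ$ and $u = (u', u'')$ accordingly. Here $|G_0|$ is prime to $N$, and $\eta(u)$ depends only on $u'$. Let $u$ be uniform, and put $j := |\langle u'' \rangle|$. Given $u'$ and $j$, the subgroup $\langle u \rangle$ is determined, and $\Lambda(u)$ is a uniformly random sublattice of index $j$ in $\Lambda(u')$. Also, $\Prob(j < \sqrt{N}) \leq \sum_{i > \sqrt{N}}i^{-k} = O(N^{-1/2})$. Hence
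\[|\hat{f}_g(\eta)| \leq \Phi(g) + O(N^{-1/2}), \qquad \text{where } \Phi(g) := \bE\big(\mathbf{1}(j \geq \sqrt{N})\,|T_j\psi(g\Lambda(u'))|\big).\]
The distribution of $\Lambda(u')$ is invariant under $\GL_k(\bZ)$, so $\Phi$ is a function of $g\bZ^k \in \mc{L}_k$. If $g\bZ^k$ has distribution $\mu_k$, then the distribution of $g\Lambda(u')$ in $\mc{L}_k$ is invariant under $\SL_k(\bR)$, so it is again $\mu_k$. As $j$ is independent of $u'$, \eqref{hecke} gives $\int\Phi\,d\mu_k = O(N^{-1/10})$.

We have $|\Phi(g'g) - \Phi(g)| = O(\|g' - I_k\|)$, because $\psi$ has this property. For moderate $g$, the map $g' \mapsto g'g\bZ^k$ is injective on a ball of radius $n^{-O(1)}$ around $I_k$ in $\SL_k(\bR)$. So $\Phi \geq \Phi(g)/2$ on a set of measure at least $n^{-O(1)}\Phi(g)^{k^2}$. It follows that $\Phi(g)^{k^2+1} \leq n^{O(1)}N^{-1/10}$, which implies the lemma.
\end{proof}

The next lemma uses only \eqref{scale}. Its proof is a form of Kloosterman's fourth moment argument.

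\begin{lem}\label{kloos} If $\eta$ has order $q > \exp(n^{0.96})$, then $|\widehat{\partial_vf_g}(\eta)| \leq q^{-1/5}$ for every $v \in G^k$.
\end{lem}

\begin{proof} Write $f := f_g$ and $D := |G|$. Let $a, b \in \bZ/D\bZ$ be such that $b - a$ is a unit. Replacing $u$ with $(b-a)^{-1}(u + av)$ and using \eqref{scale}, we get
\[\widehat{\partial_vf}(\eta) = \bE_uf(u+av)f(u+bv)\Gamma_u(a,b), \qquad \text{where } \Gamma_u(a,b) := \eta\big((b-a)^{-1}(u+av)\big).\]
Put $\Gamma_u(a,b) := 0$ if $b-a$ is not a unit. Averaging over all $a$ and $b$ and applying the Cauchy--Schwarz inequality twice, we obtain
\[\Big(\frac{\varphi(D)}{D}\,|\widehat{\partial_vf}(\eta)|\Big)^4 \leq \bE_{a,a',b,b'}\,\bE_u\,\Gamma_u(a,b)\overline{\Gamma_u(a',b)\Gamma_u(a,b')}\,\Gamma_u(a',b').\]
The average over $u$ vanishes unless the four differences are units and $q$ divides
\[\frac{1}{b-a} - \frac{1}{b-a'} - \frac{1}{b'-a} + \frac{1}{b'-a'} = \frac{(a-a')(b'-b)(b+b'-a-a')}{(b-a)(b-a')(b'-a)(b'-a')}.\]
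Modulo $q$, the three factors of the numerator have joint density at most $2$ with respect to the uniform distribution. If their product vanishes, then they are divisible by $q_1$, $q_2$, $q_3$ respectively, for some factorization $q = q_1q_2q_3$. This has probability at most $q^{-1+o(1)}$. Since $D/\varphi(D) = O(\log n)$, the lemma follows.
\end{proof}

\begin{cor}\label{U3} If $g$ is moderate, then $\|f_g\|_{U^3} \leq \exp(-n^{0.95})$.
\end{cor}

\begin{proof} By Lemma \ref{kloos} and Parseval's identity, the characters of order greater than $\exp(n^{0.96})$ contribute at most $\exp(-\frac{2}{5}n^{0.96})$ to $\|f_g\|_{U^3}^8$. Since $G^k$ is generated by $kd\ell$ elements, there are at most $\exp(\tO(n^{0.96}))$ other characters. By Lemma \ref{linear}, each of them contributes at most
\[\bE_v|\widehat{\partial_vf_g}(\eta)|^2 = \sum_{\chi}|\hat{f}_g(\chi)|^2|\hat{f}_g(\chi\eta)|^2 \leq \exp(-2n^{0.97}). \qedhere\]
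\end{proof}

\subsection{Bounds for three-dimensional arrays} Put $\nu := \lfloor n^{0.4} \rfloor$ and $[\nu] := \{1, \dots, \nu\}$.

\begin{lem}\label{array} For each $a = (a_1,a_2,a_3) \in [\nu]^3$, fix a moderate $g_a$. Let $\alpha_{i,b}$, for $1 \leq i \leq 3$ and $b \in [\nu]$, be independent uniform elements of $G^k$. Then
\[\Prob\Big(\Big|\nu^{-3}\sum_{a \in [\nu]^3}f_{g_a}(\alpha_{1,a_1} + \alpha_{2,a_2} + \alpha_{3,a_3})\Big| > n^{-0.1}\Big) \leq \exp(-n^{0.94}).\]
\end{lem}

\begin{proof} Let $j := \lceil n^{0.94} \rceil$, and expand the $2j$-th moment of the average. Suppose that some $a$ occurs exactly once in a term. Then every other factor omits at least one of $\alpha_{1,a_1}$, $\alpha_{2,a_2}$, $\alpha_{3,a_3}$. Applying the Cauchy--Schwarz inequality once for each of these variables bounds the absolute value of the expectation of the term by $\|f_{g_a}\|_{U^3}$.

The remaining terms involve at most $j$ distinct indices $a$, so their proportion is at most
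\[\binom{\nu^3}{j}j^{2j}\nu^{-6j} \leq (ej/\nu^3)^j \leq n^{-j/4}.\]
By Corollary \ref{U3} and Markov's inequality, the probability is at most $n^{j/5}(\exp(-n^{0.95}) + n^{-j/4})$, which is less than $\exp(-n^{0.94})$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{last}

We now take $m = n$. Let $y_1, \dots, y_k$ be the columns of $Y$, and put $\cl(Y) := (\cl(y_1), \dots, \cl(y_k))$. If $X$ is good, let $Q_Y$ be the symmetric matrix of the form $z \mapsto q_n(-P(X)^{-1}Yz, z)$ on $\bR^k$. Since $\|P(X)^{-1}\| \leq n^{O(1)}$, the eigenvalues of $Q_Y$ lie between $n^{-O(1)}$ and $n^{O(1)}$. By \eqref{param}, we have
\begin{equation}\label{Psi}
\Psi(X,Y) = f_{Q_Y^{1/2}}(\cl(Y)).
\end{equation}
These statements hold for any integral $Y$ with bounded entries. By Lemmas \ref{good} and \ref{sf}, with probability $1 - O(n^{-0.4})$, the matrix $X$ is good and $G$ is admissible.

\subsection{Choosing the rows to modify} Let $N := 3k\lceil 2\nu/\ep \rceil$. For $s \in \{\ell, \ell + N, \ell + 2N, \dots\}$ with $s + N \leq \rho$, put $I := \{s+1, \dots, s+N\}$ and $V := (\cl(e_i))_{i \in I}$. By the chain rule and Theorem \ref{entropy}, we have
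\[H(V \mid \Theta_s) \geq \sum_{i=s}^{s+N-1}h_n(i) \geq NB_n - \tO(n^{0.9}).\]
Conditioning further on $\cl(Y)$ lowers this entropy by at most $H(\cl(Y) \mid \Theta_s) - H(\cl(Y) \mid \Theta_{s+N})$. These differences sum to at most $kB_n$, and the number of choices of $s$ has order $n^{0.1}$. So we may fix $s$ such that, with $Z := (\Theta_s, \cl(Y))$, we have
\begin{equation}\label{block}
H(V \mid Z) \geq NB_n - \tO(n^{0.9}).
\end{equation}

Divide $I$ into $3k$ sets $I_{ij}$ of equal size, where $1 \leq i \leq 3$ and $1 \leq j \leq k$. A \textbf{selection} is a family $\iota$ of injections $\iota_{ij} : [\nu] \ra I_{ij}$. Fix $\xi_0 \neq \xi_1$ in $S$, and put $c := \xi_1 - \xi_0$. Given a selection and $a \in [\nu]^3$, let $Y_a$ be obtained from $Y$ by adding $c$ to the $3k$ entries in the positions $(\iota_{ij}(a_i), j)$. Then
\begin{equation}\label{Ya}
\cl(Y_a) = \cl(Y) + \sum_{i=1}^{3}c\,\big(V_{\iota_{ij}(a_i)}\big)_{1 \leq j \leq k}.
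\end{equation}

\subsection{The modified matrices have no bias}

\begin{lem}\label{nobias} With probability $1 - \tO(n^{-0.04})$, every selection satisfies
\[\nu^{-3}\sum_{a \in [\nu]^3}\Psi(X, Y_a) = O(n^{-0.1}).\]
\end{lem}

\begin{proof} We first discretize the quadratic forms. Suppose that $X$ is good. Since $Q_Y$ is a quadratic polynomial in the entries of $Y$, we can write
\[Q_{Y_a} = Q'_{a_1a_2} + Q''_{a_1a_3} + Q'''_{a_2a_3}\]
with $3\nu^2$ symmetric matrices whose entries are at most $n^{O(1)}$ in absolute value. Round these entries to multiples of $n^{-C_3}$, and let $g_a$ be the positive square root of the rounded sum. If the constants $C_2$ and $C_3$ are large, then $g_a$ is moderate and $\|g_aQ_{Y_a}^{-1/2} - I_k\| \leq 1/n$. So \eqref{Psi} gives
\[\Psi(X,Y_a) = f_{g_a}(\cl(Y_a)) + O(1/n).\]
The system $(g_a)_a$ belongs to a deterministic family $\mc{Q}$ of systems of moderate matrices, and $\log|\mc{Q}| = O(\nu^2\log n) = \tO(n^{0.8})$.

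Recall that $Z$ determines $G$ and $\cl(Y)$. If $G$ is admissible, let $\mc{E}(Z)$ be the set of $V \in G^I$ for which some selection and some system in $\mc{Q}$ satisfy
\[\Big|\nu^{-3}\sum_af_{g_a}(u_a)\Big| > n^{-0.1},\]
where $u_a$ denotes the right-hand side of \eqref{Ya}. Otherwise, let $\mc{E}(Z)$ be empty.

To bound the density of $\mc{E}(Z)$, fix a selection and a system, and let $V$ be uniform in $G^I$. Absorbing $\cl(Y)$ into the term with $i = 1$, we have $u_a = \alpha_{1,a_1} + \alpha_{2,a_2} + \alpha_{3,a_3}$, where the $\alpha_{i,b}$ are independent and uniform on cosets of $(cG)^k$. Their joint density with respect to the uniform distribution is at most $[G:cG]^{3k\nu} \leq \exp(\tO(n^{0.4}))$. The number of selections is also at most $\exp(\tO(n^{0.4}))$. By Lemma \ref{array}, the density of $\mc{E}(Z)$ is at most
\[\exp\big(\tO(n^{0.8}) - n^{0.94}\big) \leq \exp(-n^{0.94}/2).\]
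By Lemma \ref{transfer} and \eqref{block}, the probability that $X$ is good and the actual $V$ lies in $\mc{E}(Z)$ is $\tO(n^{0.9 - 0.94})$. This proves the lemma.
\end{proof}

\subsection{The modified matrices are typical}

\begin{proof}[Proof of Theorem \ref{main2}] Given $Y$, we choose a random selection, independently of $X$. We take the $\iota_{ij}$ independently, each uniform among the injections whose images consist of rows in which $y_j$ has the entry $\xi_0$. By Chebyshev's inequality, such injections exist with probability $1 - O(1/\nu)$. If they do not, we use an arbitrary selection.

Fix $a$. Outside this exceptional event, $Y_a$ is obtained by changing one uniformly chosen entry $\xi_0$ to $\xi_1$ in each of the $3k$ sets of positions $I_{ij} \times \{j\}$. Consider this operation on one such set. At a configuration with $n_0$ entries $\xi_0$ and $n_1$ entries $\xi_1$, the new distribution has density
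\[\frac{\Prob(\xi = \xi_0)\,n_1}{\Prob(\xi = \xi_1)\,(n_0+1)}\]
with respect to the old one. By Chebyshev's inequality, this density is $1 + O(\nu^{-1/3})$ with probability $1 - O(\nu^{-1/3})$. Hence the total variation distance between $Y_a$ and $Y$ is $O(\nu^{-1/3})$. Averaging over $a$ and applying Lemma \ref{nobias}, we obtain
\[\bE_X\big|\bE_Y\Psi(X,Y)\big| \leq \bE\Big|\nu^{-3}\sum_{a \in [\nu]^3}\Psi(X,Y_a)\Big| + O(\nu^{-1/3}) = \tO(n^{-0.04}) = O(n^{-1/30}). \qedhere\]
\end{proof}

\end{document}
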